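\documentclass[runningheads]{llncs}
\usepackage{amsmath,amssymb,booktabs,enumerate}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[hypertexnames=false]{hyperref}
\usepackage{cleveref}

\renewcommand{\paragraph}[1]{\smallskip\noindent\textbf{#1}~~}
\newcommand{\op}[1]{\textup{\textsc{#1}}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\key}{\mathrm{key}}
\newcommand{\clock}{\mathrm{clock}}
\newcommand{\exit}{\mathrm{exit}}
\newcommand{\rt}{\mathrm{root}}
\newcommand{\suc}{\mathrm{succ}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\size}{\mathrm{size}}
\newcommand{\ex}{\mathrm{ex}}

\begin{document}

\title{Minimum Arborescences in Planar and Minor-Free Graphs in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Minimum Arborescences in Minor-Free Graphs in Linear Time}
\institute{}
\maketitle

\begin{abstract}
The minimum arborescence problem, or directed minimum spanning tree problem,
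generalizes both minimum spanning trees and single-pair shortest paths.
On planar graphs, those two problems have been solvable in linear time for
decades. For arborescences with real costs, however, the best published bound
is $O(n\log n)$. No implementation of Edmonds' algorithm can improve on it,
because the order of its contractions can be used to sort.
We show that a minimum arborescence can be found in deterministic $O(n)$ time
in planar graphs, and more generally in every class of graphs that excludes a
fixed minor. Costs are arbitrary reals, and are only added, subtracted, and
compared.

\medskip

The algorithm keeps successor forests like those that Stanford and Veanes used for
dead state detection. We keep such a forest in every region of a recursive
division, with the boundary of the region in the role of the open states.
The rest of the graph can then access the region through shortest-path searches
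that never overlap, and these searches can be run in batches and merged.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Connecting every vertex of a directed graph to a given target as cheaply as
possible is one of the basic problems of combinatorial optimization.
A solution, called a \emph{minimum arborescence}, selects one outgoing edge at
every other vertex so that all selected paths lead to the target.
If the costs are symmetric, this is the minimum spanning tree problem.
If the costs are nonnegative and every vertex has a free edge to a vertex $s$,
it is the problem of finding a shortest path from $s$ to the target.

\paragraph{Motivating question.}
Both of these special problems are fully understood on planar graphs.
Cheriton and Tarjan found minimum spanning trees in linear time~\cite{CT76}, and
Henzinger, Klein, Rao, and Subramanian did the same for shortest
paths~\cite{HKRS97}. Both results were later extended to every proper
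minor-closed class~\cite{Mares04,TM09}.
Can minimum arborescences be found in linear time on these graphs too?
To our knowledge, this question has remained open even in the planar case.

\paragraph{Prior work.}
The standard method is the cycle contraction algorithm of Chu and
Liu~\cite{CL65}, Edmonds~\cite{Edmonds67}, and Bock~\cite{Bock71}.
For $n$ vertices and $m$ edges, Tarjan implemented it in $O(m\log n)$
time~\cite{Tarjan77,CFM79}, and Gabow, Galil, Spencer, and Tarjan in
$O(m+n\log n)$ time~\cite{GGST86}.
For integer costs on the word RAM, Mendelson, Tarjan, Thorup, and Zwick obtained
$O(m\log\log n)$ deterministic and $O(m\sqrt{\log\log n})$ expected
time~\cite{MTTZ06}. We know of no better published bounds for planar graphs.

With real costs, the method itself is an obstacle, since it can be made to
sort~\cite{GGST86,BKW23}. This happens already on a star.
Give the center edges of distinct positive costs to the leaves, a free edge back
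from each leaf, and a very expensive edge to the target.
The leaves are then contracted into the center in sorted order.
Lov\'asz~\cite{Lovasz85} and Fischer and Oshman~\cite{FO19} avoid such chains of
contractions by computing shortest paths. They need $O(\log n)$ rounds, however,
so even linear-time shortest paths yield only $O(n\log n)$.

\paragraph{This paper.}
We answer the question positively.

\begin{theorem}
\label{thm:main}
Fix a graph $H$. Given a directed graph with real edge costs whose underlying
graph has no $H$-minor, a minimum arborescence can be found deterministically in
linear time.
\end{theorem}

Our algorithm keeps a forest resembling that of Stanford and Veanes~\cite{SV23}.
They study a partly explored graph, in which a state is \emph{closed} once all
its outgoing edges are known and \emph{open} until then.
Each undecided closed state keeps a single \emph{successor}, cycles are merged,
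and the successors form a forest whose roots are open.
One can then tell whether an edge leads anywhere new by looking at the root of
its head.

We build such a forest in one region of the graph at a time.
In their terminology, the boundary vertices of the region are open, its other vertices are closed, and
successor edges have reduced cost zero. The forest has two consequences.
First, all that matters about the region from then on is a set of distances
between its boundary vertices (\Cref{lem:eliminate}).
Second, a shortest-path search from a group of boundary vertices can stop as
soon as it touches a tree with a root outside the group.
Searches from disjoint groups therefore occupy disjoint parts of the region, and
they can be joined when the groups are contracted together (\Cref{lem:search}).

To avoid sorting, we let each search run a bounded number of steps ahead of the
rest of the graph, following the ``limited attention span'' technique
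of~\cite{HKRS97}. Large priority queues then handle batches of steps, and only
small ones handle single edges. A batch becomes invalid only when two groups of
boundary vertices are merged, and in a region with a small boundary this is
rare.

\paragraph{Contributions.}
The paper contains:
\begin{itemize}
\item a reduction that replaces each region by a network on its boundary, while
preserving the minimum arborescence problem (\Cref{sec:first});
\item a mergeable data structure for searching these networks without building
them, which gives linear time on any graph with a suitable recursive division
(\Cref{sec:linear}); and
\item the resulting optimal algorithm for minor-free graphs, including planar
graphs and graphs of bounded genus (\Cref{sec:minor}).
\end{itemize}
Definitions are in \Cref{sec:prelim}. Related work and remaining questions are
in \Cref{sec:rw,sec:conclusion}.

\section{Arborescences and Divisions}
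\label{sec:prelim}

\subsection{Problem Statement}

Let $G=(V,E)$ be a directed graph with $n\ge2$ vertices, $m$ edges, costs
$c\colon E\to\mathbb R$, and a \emph{target} $\rho\in V$.

\begin{definition}
An \emph{arborescence} is an acyclic set of edges with exactly one edge leaving
each vertex other than $\rho$, and none leaving $\rho$.
The \emph{minimum arborescence problem} is to find one of least total cost.
This cost is written $\OPT(G)$.
\end{definition}

Trees directed away from $\rho$ are obtained by reversing all edges.
After linear-time preprocessing, we may assume that every vertex can reach
$\rho$ and that $G$ has no loops or parallel edges.
We may also assume $c\ge0$, by subtracting the least cost from all costs.
The machine is a RAM with $O(\log n)$-bit words, plus real registers that can
only be added, subtracted, and compared.\footnote{Subtraction can be avoided by
storing each real as a formal difference of two sums~\cite{PR05}. Our results
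therefore hold in the comparison-addition model.}

The following is a variant of the recursive divisions
of~\cite{Frederickson87,HKRS97}.

\begin{definition}
\label{def:division}
Fix an integer $\lambda\ge3$. Let $r_i=2^{\lambda^i}$, and let $h\ge1$ be least
with $r_h\ge m$. A \emph{division} of $G$ is a sequence of partitions
$\mathcal P_0,\dots,\mathcal P_h$ of $E$, each refining the next, where
$\mathcal P_0$ consists of single edges and $\mathcal P_h=\{E\}$.
The parts of $\mathcal P_i$ are the \emph{regions} of level $i$.

The \emph{boundary} $\partial R$ of a region of level $0$ consists of the two
ends of its edge. At higher levels, it consists of those vertices of $R$ that
equal $\rho$ or are incident with an edge outside $R$.
Let $B_i=\sum_{R\in\mathcal P_i}|\partial R|$. We require that
\begin{enumerate}[(i)]
\item each region of level $i$ has at most $r_i$ edges; and
\item $B_i=O(m/r_{i-1}^4)$ for $1\le i<h$.
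\end{enumerate}
\end{definition}

We treat $\lambda$ and the constant in (ii) as fixed.
A division is given as a tree, in which the \emph{children} of a region are the
regions one level down that it contains.
Since $G$ is connected, all boundaries are nonempty.
Also $B_i\le B_{i-1}\le 2m$.
By counting the edges of each region at each of its boundary vertices, all
boundaries can be computed bottom-up in time $O(\sum_i B_i)=O(m)$.

\subsection{Existing Approaches}

We use the two classical reduction steps~\cite{CL65,Edmonds67,Bock71}, and the
procedure of Camerini, Fratta, and Maffioli for undoing them~\cite{CFM79}.

\begin{proposition}
\label{prop:edmonds}
Let $N$ be a directed multigraph with nonnegative costs in which every vertex
can reach $\rho$. Let $N'$ arise from $N$ by a sequence of the following steps:
\begin{enumerate}[(i)]
\item at a vertex other than $\rho$, subtract the least outgoing cost from all
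outgoing edges;
\item contract a cycle of zero-cost edges that avoids $\rho$, and delete loops.
\end{enumerate}
Given the contracted cycles and a minimum arborescence of $N'$, one can find a
minimum arborescence of $N$ in time linear in the number of vertices of $N$.
\end{proposition}

\begin{proof}
Step (i) changes the cost of all arborescences equally.
In step (ii), the image of an arborescence contains an arborescence of the
contracted graph. Conversely, an arborescence of the contracted graph extends at
no cost: if it leaves the cycle from $u$, add all cycle edges except the one
leaving $u$.

To do all extensions at once, form the forest of nested cycles, whose leaves are
the vertices of $N$. Label each forest root other than $\rho$ by its edge in the
given arborescence, and each non-root by its edge on the cycle of its parent.
Repeatedly take a labeled root, output its edge, and delete the forest path from
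the tail of that edge up to the root. Every element of the forest is deleted at
most once. \qed
\end{proof}

\section{Algorithms}
\label{sec:algorithms}

We first give \Cref{alg:first}, which shows how regions are eliminated and
ignores efficiency. \Cref{alg:linear} then implements it in linear time
(\Cref{thm:time}). \Cref{fig:terms} collects the terminology for a region $R$ of
level at least $1$.

\begin{figure}[t]
\centering
\begin{tabular}{p{1.7cm}p{9.8cm}}
\toprule
$V_R$ & The union of the boundaries of the children of $R$. \\
Open & A vertex of $\partial R$. Note that $\partial R\subseteq V_R$. \\
Closed & A vertex of $V_R\setminus\partial R$. All its edges lie in $R$. \\
\midrule
Node & A single open vertex, or a set of closed vertices that have been
contracted together. The node is called open or closed accordingly. \\
$\suc(Z)$ & The successor edge of a closed node $Z$. \\
$\rt(Z)$ & The node at which the path of successors from $Z$ ends. \\
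Inner path & A path of nodes whose intermediate nodes are all closed. \\
\bottomrule
\end{tabular}
\caption{\emph{Top:} the vertices handled by a region $R$.
\emph{Bottom:} the forest built on them.}
\label{fig:terms}
\end{figure}

\subsection{First-Cut Algorithm}
\label{sec:first}

For every region $R$ and distinct $x,y\in\partial R$, we define a value
$D_R(x,y)\in[0,\infty]$. These values form a multigraph $N_i$ on the boundary
vertices of level $i$. It has an edge $(x,y,R)$ from $x$ to $y$ of cost
$D_R(x,y)$ whenever $R\in\mathcal P_i$ and this cost is finite.
For a single edge $R=\{(u,v)\}$, let $D_R(u,v)=c(u,v)$ and $D_R(v,u)=\infty$.
Thus $N_0=G$.

Now let $R$ have level $i\ge1$. Let $H_R$ be the subgraph of $N_{i-1}$ with
vertex set $V_R$ and the edges $(x,y,C)$ for all children $C$ of $R$.
The procedure $\op{Close}(R)$ applies the steps of \Cref{prop:edmonds} to the
closed vertices of $H_R$, until each closed node has a successor.
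We write $\pi(x)$ for the total amount subtracted at nodes containing $x$.
The \emph{reduced cost} of an edge $(x,y,C)$ between distinct nodes is
$D_C(x,y)-\pi(x)$.

Let $H'_R$ be the resulting graph on nodes, with reduced costs.
We define $D_R(x,y)$ as the least cost of an inner path from $x$ to $y$ in
$H'_R$, and we call a path attaining it a \emph{witness} of $(x,y,R)$.
Let $N'_{i-1}$ be the union of the graphs $H'_R$ over all $R\in\mathcal P_i$.

\begin{algorithm}[t]
\small
\caption{First-cut algorithm.}
\label{alg:first}
\begin{algorithmic}[1]
\For{$i=1,\dots,h$ and each $R\in\mathcal P_i$} $\op{Close}(R)$
\EndFor
\State $A\gets\varnothing$ \Comment{$N_h$ is the single vertex $\rho$}
\For{$i=h,\dots,1$} $A\gets\op{Expand}(i,A)$
\EndFor
\State \Return $A$
\Procedure{Close}{$R$}
  \State make each $x\in V_R$ a node, with $\pi(x)=0$ and no successor
  \While{some closed node $Z$ has no successor}
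    \State $e\gets\op{Cheapest}(Z)$; $Z'\gets$ the node containing the head of $e$
    \If{$\rt(Z')\ne Z$} $\suc(Z)\gets e$
    \Else
      \State contract $e$ and the successor path from $Z'$ to $Z$ into a new node
    \EndIf
  \EndWhile
\EndProcedure
\Procedure{Cheapest}{$Z$}
  \State $e\gets$ an edge leaving $Z$ of least reduced cost $a$
  \State add $a$ to $\pi(x)$ for all $x\in Z$; \Return $e$
\EndProcedure
\Procedure{Expand}{$i,A$}
  \State $U\gets$ the successor edges of $N'_{i-1}$, and a witness of each edge of $A$
  \State find an arborescence of $N'_{i-1}$ within $U$, by backward search from $\rho$
  \State \Return its extension to $N_{i-1}$ given by \Cref{prop:edmonds}
\EndProcedure
\end{algorithmic}
\end{algorithm}

\paragraph{Invariants.}
The following properties are immediate from the code.
\begin{itemize}
\item \emph{Costs:} Reduced costs are nonnegative, successor edges have reduced
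cost zero, and $\pi=0$ on open vertices.
\item \emph{Forest:} The successor edges are acyclic. When $\op{Close}(R)$ ends,
the root of every node is open.
\item \emph{Locality:} A closed vertex of $R$ occurs in no other region of the
same level. Hence $N'_{i-1}$ arises from $N_{i-1}$ as in \Cref{prop:edmonds},
and each inner path of $N'_{i-1}$ lies in a single graph $H'_R$.
\end{itemize}
It follows by induction that every vertex of $N_i$ can reach $\rho$.
In particular, the edge requested by \op{Cheapest} exists.

The next lemma says that a node with a successor no longer needs to be spanned.
It only needs to remain available for paths that pass through it.

\begin{lemma}
\label{lem:eliminate}
$\OPT(N_i)\le\OPT(N'_{i-1})$.
\end{lemma}

\begin{proof}
Eliminate the closed nodes of $N'_{i-1}$ one at a time.
To eliminate $z$, add an edge $(u,v)$ for each pair of edges $(u,z)$, $(z,v)$
with $u\ne v$, give it the sum of their costs, and delete $z$.
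Let $s$ be the head of $\suc(z)$.
A successor edge $(u,z)$ is replaced by its combination with $\suc(z)$, so the
successor edges remain acyclic and of cost zero.

We claim that this does not increase the optimum. Take an arborescence that
leaves $z$ by $(z,v)$ and enters $z$ from $u_1,\dots,u_p$.
\begin{itemize}
\item If its path from $s$ to $\rho$ avoids $z$, drop $(z,v)$ and replace each
$(u_j,z)$ by the edge $(u_j,s)$ of the same cost.
\item Otherwise that path enters $z$, say from $u_1$. Replace $(u_1,z)$ and
$(z,v)$ by $(u_1,v)$. For $j\ge2$, replace $(u_j,z)$ by $(u_j,s)$.
\end{itemize}
In both cases $s$ still reaches $\rho$, and hence so does every remaining node.
We obtain an arborescence of no greater cost.

At the end, only open vertices remain. Each edge $(x,y)$ stands for a walk
through closed nodes in some $H'_R$, so it costs at least $D_R(x,y)$. \qed
\end{proof}

\begin{theorem}
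\label{thm:first}
\Cref{alg:first} returns a minimum arborescence of $G$.
\end{theorem}

\begin{proof}
Suppose that $A$ is a minimum arborescence of $N_i$, as it is for $i=h$.
In $U$, every closed node reaches an open vertex by successors, and every open
vertex reaches $\rho$ by witnesses. So $U$ contains an arborescence of
$N'_{i-1}$. The total cost of $U$ is at most the cost of $A$, which is at most
$\OPT(N'_{i-1})$ by \Cref{lem:eliminate}.
Since costs are nonnegative, every arborescence within $U$ is minimum.
By \Cref{prop:edmonds}, \op{Expand} returns a minimum arborescence of $N_{i-1}$.
\qed
\end{proof}

\paragraph{Complexity.}
The graphs $N_i$ have few vertices, so there are few calls to \op{Cheapest} at
the higher levels. The difficulty lies in their edges, since tabulating $D_R$
means computing distances between all pairs of boundary vertices.
We now show how to answer the calls without these tables.

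\subsection{Linear Algorithm}
\label{sec:linear}

All data structures in this subsection are immutable: an operation returns a new
object, and its arguments remain usable. Dictionaries are balanced search trees
with path copying~\cite{DSST89}. Ties are broken by a fixed order on regions, so
repeating an operation gives the same result.

\paragraph{Cursors.}
Let $C$ be a region of level below $h$. For a nonempty set
$S\subseteq\partial C$ with \emph{offsets} $\tau\colon S\to\mathbb R$, let
\[
\exit_C(S,\tau)=\min\{\tau(x)+D_C(x,y) : x\in S,\ y\in\partial C\setminus S\},
\]
where $\min\varnothing=\infty$. A \emph{cursor} $q$ on $C$ for $(S,\tau)$ is a
partial computation of this value. It has a key and a finite clock, with
\begin{equation}
\label{eq:cursor}
\clock(q)\le\key(q)\le\exit_C(S,\tau).
\end{equation}
The clock is used only in proofs. The cursor is \emph{valid at} a real number
$t$ if $\clock(q)\le t\le\key(q)$. A cursor may be \emph{ready}. In that case it
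supplies an edge $(x,y,C)$ with $x\in S$, $y\notin S$, and
$\tau(x)+D_C(x,y)=\key(q)$. There are four operations:
\begin{itemize}
\item $\op{Start}(C,x)$ returns a cursor for $\{x\}$, with offset $0$ and clock
$0$.
\item $\op{Shift}(q,a)$ adds $a$ to the offsets, the clock, and the key.
\item $\op{Advance}(q)$ requires that $q$ has finite key and is not ready.
It returns a cursor for the same $(S,\tau)$ whose clock is $\key(q)$.
\item $\op{Merge}(q,q',t)$ requires cursors on $C$ for disjoint sets, both valid
at $t$. It returns a cursor for the union, with the same offsets and clock $t$.
\end{itemize}
At level $0$, these take constant time: the key is always $\exit_C(S,\tau)$, and
the cursor is ready whenever the key is finite.
From now on, let $R$ have level $i\ge1$, and assume that its children provide
cursors.

\paragraph{Bundles.}
A \emph{bundle} $\beta$ for a nonempty set $X\subseteq V_R$ with offsets $\tau$
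contains one cursor for $(X\cap\partial C,\tau)$ on each child $C$ whose
boundary meets $X$. Its \emph{first} cursor is the one of least key, and
$\key(\beta)$ is that key. By \eqref{eq:cursor},
\begin{equation}
\label{eq:bundle}
\tau(x)+D_C(x,y)\ge\key(\beta)
\quad\text{for each edge $(x,y,C)$ of $H_R$ leaving $X$.}
\end{equation}
If the first cursor is ready, its edge leaves $X$ and attains equality.
A bundle is valid at $t$ if all its cursors are.
It is then also valid at every real $t'$ with $t\le t'\le\key(\beta)$.

A bundle is stored in two search trees, ordered by child and by key, together
with a common additive term. It can thus be shifted in constant time.
Let $\size(X)=\sum_C|X\cap\partial C|\le2r_i$, where $C$ ranges over the children
of $R$. For bundles on disjoint sets that are both valid at $t$, the operation
$\op{Join}(\beta,\beta',t)$ inserts the cursors of the bundle of smaller size
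into the other one. It shifts them to account for the additive terms, and calls
$\op{Merge}(\cdot,\cdot,t)$ whenever two cursors lie on the same child.
The result is a bundle for the union, valid at $t$.
If the smaller size is $w$, this takes at most $w$ calls to \op{Merge} and
$O(w\log r_i)$ further time.

\paragraph{Closing a region.}
During $\op{Close}(R)$, each node $Z$ holds a bundle $\beta_Z$ for $Z$ with
offsets $-\pi$, valid at $0$. The values $\pi$ are not stored separately.
We create the initial bundles by calling $\op{Start}(C,x)$ once for each child
$C$ and each $x\in\partial C$. When a cycle is contracted, we join its bundles at
time $0$. The procedure \op{Cheapest} is implemented as in \Cref{alg:linear}.
The partitions into nodes and into trees change only by unions, and we maintain
them by relabeling the smaller set.
At the end, we store $\beta_Z$, $\size(Z)$, and $\rt(Z)$ for every node $Z$.

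\paragraph{Searches.}
A cursor on $R$ will run Dijkstra's algorithm in $H'_R$.
Fix $S\subseteq\partial R$ with offsets $\tau$. For a node $Z$ outside $S$, let
$\dist(Z)$ be the minimum, over $x\in S$, of $\tau(x)$ plus the cost of an inner
path from $x$ to $Z$. Then $\exit_R(S,\tau)$ is the least value of $\dist$ on
$\partial R\setminus S$.

A \emph{search} $\sigma$ for $(S,\tau)$ has a dictionary of \emph{settled}
nodes, which include the vertices of $S$. Each settled node $Z$ has a label
$d(Z)$ and a path from $S$, and each $x\in S$ has label $\tau(x)$ and the
trivial path. The search also has a bundle for the union of its settled nodes,
in which $x\in Z$ has offset $d(Z)-\pi(x)$.
The key and the first cursor of $\sigma$ are those of this bundle.
Labels are stored only through the offsets, so shifting the bundle shifts the
search. A path is stored as a linked list of edges, from last to first, in which
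each cell also records the starting vertex.

Suppose that the first cursor is ready and its edge enters the node $Z$.
If $\rt(Z)\notin S$, we say that $\sigma$ has \emph{escaped}.
A search is \emph{stopped} if it has escaped or its key is $\infty$.
Otherwise \op{Step} applies to it, and does one of two things:
\begin{itemize}
\item If the first cursor is not ready, it advances that cursor. This step has
\emph{weight} $1$.
\item If the first cursor is ready, it settles $Z$. This step has weight
$\size(Z)$.
\end{itemize}
In $O(\log r_i)$ time we can test whether a search is stopped, and find the
weight of its next step without taking it.

A cursor on $R$ is a pair $(\sigma,\sigma^+)$ of searches, where $\sigma^+$ is
obtained from $\sigma$ by \op{LookAhead}. Its key is $\key(\sigma^+)$, and it is
ready if $\sigma^+$ has escaped. To shift it, we shift both searches.
The other operations are given in \Cref{alg:linear}.

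\begin{algorithm}[t]
\small
\caption{Linear time algorithm, for a region $R$ of level $i\ge1$.}
\label{alg:linear}
\begin{algorithmic}[1]
\State main loop, \op{Close}, and \op{Expand} as in \Cref{alg:first}, with bundles $\beta_Z$
\Procedure{Cheapest}{$Z$}
  \While{the first cursor $q$ of $\beta_Z$ is not ready} replace $q$ by $\op{Advance}(q)$
  \EndWhile
  \State $\beta_Z\gets\op{Shift}(\beta_Z,-\key(q))$; \Return the edge of $q$
\EndProcedure
\Procedure{Step}{$\sigma$} \Comment{$\sigma$ is not stopped}
  \State $\beta\gets$ the bundle of $\sigma$; $q\gets$ its first cursor; $k\gets\key(q)$
  \If{$q$ is not ready} \Return $\sigma$ with $q$ replaced by $\op{Advance}(q)$
  \EndIf
  \State let the edge $e$ of $q$ lead from node $Y$ to node $Z$
  \State settle $Z$, with label $k$ and with the path of $Y$ followed by $e$
  \State \Return the resulting search, with bundle $\op{Join}(\beta,\op{Shift}(\beta_Z,k),k)$
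\EndProcedure
\Procedure{LookAhead}{$\sigma$}
  \State $\sigma^+\gets\sigma$; $b\gets r_{i-1}$
  \While{$\sigma^+$ is not stopped and its next step has weight $w\le b$}
    \State $\sigma^+\gets\op{Step}(\sigma^+)$; $b\gets b-w$
  \EndWhile
  \State \Return $(\sigma,\sigma^+)$
\EndProcedure
\Procedure{Start}{$R,x$}
  \State \Return \op{LookAhead} of the search with settled node $\{x\}$ and bundle $\beta_{\{x\}}$
\EndProcedure
\Procedure{Advance}{$(\sigma,\sigma^+)$}
  \State \Return $\op{LookAhead}(\op{Step}(\sigma^+))$
\EndProcedure
\Procedure{Merge}{$(\sigma_1,\sigma_1^+),(\sigma_2,\sigma_2^+),t$}
  \For{$j=1,2$}
    \While{$\key(\sigma_j)<t$} $\sigma_j\gets\op{Step}(\sigma_j)$
    \EndWhile
  \EndFor
  \State $\sigma\gets$ their union: insert the smaller dictionary into the larger, and
  \Statex \hspace{2.2cm}join the bundles at time $t$
  \State \Return $\op{LookAhead}(\sigma)$
\EndProcedure
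\end{algorithmic}
\end{algorithm}

\paragraph{Invariants.}
A search for $(S,\tau)$ is \emph{sound at} $t$ if the following hold.
\begin{itemize}
\item \emph{Ownership:} Every settled node has its root in $S$.
\item \emph{Labels:} Every settled closed node $Z$ has $d(Z)=\dist(Z)\le t$, and
its stored path is an inner path attaining $\dist(Z)$.
\item \emph{Validity:} The bundle is valid at $t$.
\end{itemize}
Such a search $\sigma$ is also sound at every real $t'$ with
$t\le t'\le\key(\sigma)$.

\begin{lemma}
\label{lem:search}
Let $\sigma$ be a search for $(S,\tau)$ that is sound at $t$, and let
$k=\key(\sigma)$.
\begin{enumerate}[(a)]
\item Every unsettled node $Z$ has $\dist(Z)\ge k$. In particular,
$k\le\exit_R(S,\tau)$.
\item If $\sigma$ has escaped, it yields an edge $(x,y,R)$ with $x\in S$,
$y\notin S$, and $\tau(x)+D_R(x,y)=k$, together with a witness.
\item If $\sigma$ is not stopped, then $\op{Step}(\sigma)$ is sound at $k$.
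\item If $\sigma'$ is a search for $(S',\tau')$ that is sound at $t$, and
$S\cap S'=\varnothing$, then the union of $\sigma$ and $\sigma'$ is well defined
and sound at $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take an inner path from $x\in S$ to $Z$. Let $e$ be its first edge into an
unsettled node, and let $Y$ be the node that $e$ leaves.
Either $Y$ is the starting vertex, or it is a settled closed node.
In both cases, $\tau(x)$ plus the cost of the path up to $Y$ is at least $d(Y)$.
By \eqref{eq:bundle}, $d(Y)$ plus the reduced cost of $e$ is at least $k$.
The rest of the path has nonnegative cost.
Finally, the open vertices outside $S$ are unsettled, by ownership.

For (b) and (c), first suppose that the first cursor is ready, with an edge $e$
from $Y$ to $Z$. Then $Z$ is unsettled. The path of $Y$ followed by $e$ shows
that $\dist(Z)\le k$, and (a) gives equality.

(b) Let this path start at $x$. Extend it by the successor path from $Z$ to
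$y=\rt(Z)$, which costs nothing. This gives $\tau(x)+D_R(x,y)\le k$.
Equality holds by (a), so the extended path is a witness.

(c) The search is sound at $k$, and advancing the first cursor gives a cursor
valid at $k$. If instead $Z$ is settled, then $\rt(Z)\in S$, so ownership is
preserved. The node $Z$ is closed, because an open node is its own root and $S$
is already settled. Its label is $\dist(Z)=k$.
The bundle $\op{Shift}(\beta_Z,k)$ has offsets $k-\pi$ and is valid at $k$, so
the join is permitted and has the required offsets.

(d) Each node has only one root. By ownership, the two searches have no settled
node in common, so their bundles can be joined at $t$.
Only the labels remain to be checked. Let $Z$ be a closed node settled in
$\sigma$. It is unsettled in $\sigma'$, so by (a) its distance from
$(S',\tau')$ is at least $\key(\sigma')\ge t\ge d(Z)$.
Hence $d(Z)$ is also its distance from the union.
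The nodes of $\sigma'$ are symmetric. \qed
\end{proof}

\begin{theorem}
\label{thm:correct}
The cursors of \Cref{alg:linear} meet their specification, and the algorithm
returns a minimum arborescence of $G$.
\end{theorem}

\begin{proof}
We use induction on the level of $R$; termination is shown in \Cref{thm:time}.
In $\op{Cheapest}(Z)$, the key stays finite by \eqref{eq:bundle}, because some
edge leaves $Z$. After each \op{Advance}, the bundle is valid at its previous
key, and hence at its new one. When the loop ends, the key is the least reduced
cost of an edge leaving $Z$, and the edge of $q$ attains it.
The shift updates $\pi$ and makes the bundle valid at $0$ again.
So $\op{Close}(R)$ behaves as in \Cref{alg:first}.

Next we show that, in each cursor $(\sigma,\sigma^+)$ on $R$, the search
$\sigma$ is sound at the clock. By \Cref{lem:search}(c), $\sigma^+$ is then
sound at a time no earlier than the clock. Parts (a) and (b) of the lemma give
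\eqref{eq:cursor} and the edge of a ready cursor.

The claim is clear for \op{Start} and \op{Shift}.
In \op{Advance}, the search $\sigma^+$ is not stopped, and part (c) applies.
In \op{Merge}, the steps taken from $\sigma_j$ repeat those of its look-ahead.
Since $\key(\sigma_j^+)\ge t$, the loop ends at $\sigma_j^+$ at the latest, so
it never calls \op{Step} on a stopped search.
The clock is at most $t$, and every step taken has key below $t$.
The resulting search is therefore sound at some time at most $t$.
Its key is at least $t$, so it is sound at $t$, and part (d) applies.

The algorithm thus carries out \Cref{alg:first}, and \Cref{thm:first} completes
the proof. \qed
\end{proof}

\begin{theorem}
\label{thm:time}
Given a division of $G$, \Cref{alg:linear} runs in $O(m)$ time.
\end{theorem}

\begin{proof}
A shift takes constant time. We charge it to its caller and identify an object
with its shifts. By an \emph{operation} we mean a call to \op{Start},
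\op{Advance}, or \op{Merge}. The bounds below hold for every finite prefix of
the execution, so they also prove termination.

\emph{A worst-case bound.}
Let $W_i$ bound the time of one operation at level $i$, including nested calls.
A step of weight $w$ makes at most $w$ operations on children and takes
$O(w\log r_i)$ further time. An operation contains at most three sequences of
steps of total weight at most $r_{i-1}$ each. Beyond these, it contains at most
one step or union, of weight or size at most $2r_i$. Hence
$W_i=O(r_i(W_{i-1}+\log r_i))$. As $W_0=O(1)$ and $r_i\ge r_{i-1}^3$, this gives
$W_i=O(r_i^2)$. A single look-ahead at level $i$ therefore takes time
\begin{equation}
\label{eq:look}
O\bigl(r_{i-1}(W_{i-1}+\log r_i)\bigr)=O(r_{i-1}^3).
\end{equation}

\emph{Committed and abandoned work.}
We classify work from the top level down. An operation on a child of $R$ is
\emph{committed} if it is called directly by $\op{Close}(R)$ or by committed
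work of $R$. The look-ahead at the end of a committed operation is
\emph{abandoned} if the cursor it returns is never passed to a committed
\op{Advance}. The \emph{committed work} of a region consists of its committed
operations, without their abandoned look-aheads.

We claim that, on every region, the committed operations start each boundary
vertex at most once and take each cursor as an argument at most once.
This is trivial for the top region, which has no cursors.
Assume it for $R$. Then the searches in the committed work of $R$ form a forest
under steps and unions: each is continued at most once.
Indeed, a cursor $(\sigma,\sigma^+)$ is continued through $\sigma^+$ by
\op{Advance}, or from $\sigma$ by \op{Merge}, and in the second case its
look-ahead is abandoned. The searches whose set $S$ contains a given open vertex
form a chain in this forest, along which the settled set grows.
By ownership, each node $Z$ is therefore settled at most once in committed work,
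and $\beta_Z$ is used at most once. The procedure $\op{Close}(R)$ also uses each
bundle at most once, and it makes one \op{Start} for each boundary vertex of each
child. This proves the claim for the children of $R$.

\emph{Abandoned work.}
By the claim, $R$ has at most $|\partial R|$ committed calls to \op{Start}, and
fewer to \op{Merge}. A committed \op{Advance} uses up one cursor and creates
one. So at most $2|\partial R|$ look-aheads of $R$ are abandoned.
By \eqref{eq:look} and \Cref{def:division}, their total time, including all
nested calls, is
\[
\sum_{1\le i<h}O(B_i\,r_{i-1}^3)=\sum_{1\le i<h}O(m/r_{i-1})=O(m).
\]

\emph{The number of advances.}
Let $a_i$ count the committed calls to \op{Advance} at level $i$, so that
$a_0=a_h=0$. Each such call accounts for the look-ahead of its argument and for
one further step. These have total weight greater than $r_{i-1}$, since the
look-ahead did not take that step. Among the committed steps at level $i$, those
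that settle a node have total weight at most $B_{i-1}$, and the others have
total weight at most $a_{i-1}$. Thus
\[
a_i\le(B_{i-1}+a_{i-1})/r_{i-1}.
\]
Since $B_{i-1}\le2m$ and $r_{i-1}\ge2$, induction gives $a_i\le2m$, and hence
$a_i\le4m/r_{i-1}$.

\emph{Committed work.}
Consider $\op{Close}(R)$ and the committed work of $R$, without the time spent
inside operations on children. Let $s=\size(V_R)$. The joins start from
single-vertex bundles of total size $s$, and use each bundle at most once.
A set at least doubles in size when it is the smaller side of a join, so the
smaller sizes sum to $O(s\log s)$. The same bound covers the unions of
dictionaries and the relabeling of nodes and trees.
There are $O(s)$ iterations in $\op{Close}(R)$.
Everything else costs $O(\log r_i)$ per committed operation on $R$ or on a child.
Summing over level $i$, and writing $r_{-1}=1$, we get
\[
O\bigl((B_{i-1}+a_{i-1}+a_i)\log^2r_i\bigr)
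=O\bigl(m\,\lambda^{2i}/r_{i-2}\bigr).
\]
The sum over all $i$ is $O(m)$, because $r_i$ grows doubly exponentially.

\emph{Expansion.}
Every edge handled by \op{Expand} was supplied by a ready cursor.
Above level $0$, we keep with it a pointer to the list for its witness from
\Cref{lem:search}(b). The final successor edges of the witness need not be
listed, since they belong to $U$ anyway. Lists may share cells. To form $U$, we
follow each list, marking cells, until we meet a marked one.
Each cell is marked at most once, and only $O(m)$ cells were created in the time
bounded above. The rest of $\op{Expand}(i,A)$ takes $O(B_{i-1}+|U|)$ time.
The total is $O(m)$. \qed
\end{proof}

\section{Application to Minor-Free Graphs}
\label{sec:minor}

It remains to compute a division in linear time. Constructions of this kind are
known~\cite{HKRS97,TM09}: one shrinks the graph repeatedly, and then divides it
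while undoing the shrinking. We include one that fits \Cref{def:division}.
It shrinks by matchings and twins, an idea that goes back to
Bodlaender~\cite{Bodlaender96}; see also~\cite{RW09}.

Fix $\ell\ge5$ such that $H$ is a minor of $K_\ell$. Graphs in this section are
simple and undirected, except for $G$. We use two published results.
\begin{itemize}
\item There is a constant $\delta$ such that every $K_\ell$-minor-free graph
with $p$ vertices has at most $\delta p$ edges~\cite{Mader67}.
\item Given a $K_\ell$-minor-free graph with $p$ vertices and nonnegative vertex
weights, one can find in deterministic $O(p)$ time two sets $V_1,V_2$ that cover
the vertices and have $|V_1\cap V_2|=O(p^{2/3})$. No edge joins
$V_1\setminus V_2$ to $V_2\setminus V_1$, and each of these two sets has at most
$2/3$ of the total weight~\cite{RW09}.
\end{itemize}

\subsection{Splitting and Shrinking}

\begin{lemma}
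\label{lem:split}
A set of $p\ge2$ edges of a $K_\ell$-minor-free graph can be split in $O(p)$
time into two sets of at most $2p/3$ edges that share $O(p^{2/3})$ vertices.
\end{lemma}

\begin{proof}
In the graph formed by these edges, subdivide each edge by a vertex of weight
$1$, and give the other vertices weight $0$. This creates no $K_\ell$-minor.
Find $V_1,V_2$ as above. An edge goes to side $j$ if its subdivision vertex lies
only in $V_j$. The remaining edges can be distributed within the size limit,
since $2\lfloor2p/3\rfloor\ge p$. A shared vertex lies in $V_1\cap V_2$ or is an
end of one of these remaining edges. \qed
\end{proof}

\begin{lemma}
\label{lem:shrink}
In a connected $K_\ell$-minor-free graph with $p\ge2$ vertices, one can find in
$O(p)$ time $\Omega(p)$ disjoint pairs of vertices whose identification gives a
connected $K_\ell$-minor-free graph.
\end{lemma}

\begin{proof}
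Take a maximal matching, and let $M$ be the set of matched vertices.
The other vertices have all their neighbors in $M$.
Group them by neighborhood, using partition refinement, and pair them up within
each group. Together with the matching, these are our pairs.
Identifying two vertices with equal neighborhoods amounts to deleting one of
them, so the result is a connected minor.

To count the groups, keep one representative of each.
While some representative has two nonadjacent neighbors, contract it into one of
them. Each contraction adds an edge within $M$, so there are at most
$\delta|M|$ of them. The neighborhoods of the remaining representatives are
distinct nonempty cliques in a minor with vertex set $M$.
That minor is $2\delta$-degenerate, so it has at most $4^\delta|M|$ nonempty
cliques. Hence there are at most $g|M|$ groups, where $g=\delta+4^\delta$.
Each leaves at most one vertex unpaired.
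The number of paired vertices is at least
$\max(|M|,\,p-g|M|)\ge p/(g+1)$. \qed
\end{proof}

\subsection{Construction of the Division}

For a partition $\mathcal Q$ of the edges of a connected graph, let
$\ex(\mathcal Q)$ be the sum, over all vertices $v$, of the number of parts
incident with $v$ minus one. The total boundary size of the parts is at most
$2\,\ex(\mathcal Q)+1$. Splitting a part increases $\ex$ by the number of
vertices that the two halves share.

\begin{proposition}
\label{prop:division}
If the underlying graph of $G$ is $K_\ell$-minor-free, then a division with
$\lambda=40$ can be computed in $O(n)$ time.
\end{proposition}

\begin{proof}
Assume $n\ge5$, and let $G_0$ be the underlying simple graph.
Apply \Cref{lem:shrink} repeatedly to get $G_1,\dots,G_J$, where $G_J$ is the
first graph with at most four vertices. It has at least three.
The sizes decrease geometrically, so they sum to $O(n)$.

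Map each edge of $G_j$ to its image in $G_{j+1}$. If the edge was contracted to
a vertex, map it to some edge at that vertex. Each edge has at most six
preimages, and each vertex has at most two.
Taking preimages \emph{lifts} an edge partition of $G_{j+1}$ to one of $G_j$.
This multiplies part sizes by at most $6$, and $\ex$ by at most $2$.

For $j=J,\dots,1$, we build a partition $\mathcal Q_j$ of the edges of $G_j$
into parts of size at most $64^j$. The partition $\mathcal Q_J$ has one part.
To get $\mathcal Q_j$, lift $\mathcal Q_{j+1}$ and apply \Cref{lem:split} until
all parts are small enough. At most $m/64^j$ lifted parts are too large.
Each has size $O(64^j)$, so it needs $O(1)$ splits, which share $O(16^j)$
vertices. The time is linear in the size of $G_j$, and
\[
\ex(\mathcal Q_j)\le2\,\ex(\mathcal Q_{j+1})+O(m/4^j).
\]
It follows that $\ex(\mathcal Q_j)=O(m/4^j)$.

Lifting $\mathcal Q_j$ all the way to $G$ defines a partition of $E$ with
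$\ex=O(m/2^j)$ and with parts of size at most $2\cdot384^j\le2^{10j}$.
These partitions are nested. Their containment tree has $O(n)$ nodes and is
recorded during the construction, so they need not be listed explicitly.
The case $j=J$ shows that $m\le2^{10J}$.

For $1\le i<h$, let $\mathcal P_i$ be the partition of $E$ given by
$j=4\cdot40^{i-1}$. Here $2^{10j}=r_i<m$, so $j<J$ and condition (i) of
\Cref{def:division} holds. Also $2^j=r_{i-1}^4<m$, which gives condition (ii).
\qed
\end{proof}

\Cref{thm:main} now follows from \Cref{prop:division} and
\Cref{thm:correct,thm:time}. We record two further consequences.
A \emph{branching} is an acyclic edge set with at most one edge leaving each
vertex.

\begin{corollary}
A maximum-weight branching of an $H$-minor-free directed graph can be found in
linear time.
\end{corollary}

\begin{proof}
Negate the weights, and add a new target with a zero-cost edge from every
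vertex. Branchings correspond to arborescences of the new graph, which is
$K_{\ell+1}$-minor-free. \qed
\end{proof}

\begin{corollary}
Fix $0<\varepsilon<1$. Suppose that every set of $p\ge2$ edges of $G$ can be
split into two sets of at most $2p/3$ edges that share $O(p^{1-\varepsilon})$
vertices. Given a recursive splitting of $E$ of this kind, a minimum
arborescence for any costs and any target can be found in $O(m)$ time.
\end{corollary}

\begin{proof}
Let $\lambda=\lceil4/\varepsilon\rceil$. For $i\ge1$, let $\mathcal P_i$ consist
of the maximal sets in the recursion with at most $r_i$ edges.
For each $p$, the sets with size in $(p,3p/2]$ are disjoint, so splitting them
adds $O(m/p^\varepsilon)$ to $\ex$. Summing over $p=(3/2)^jr_i$ for $j\ge0$
gives $B_i=O(m/r_i^\varepsilon)=O(m/r_{i-1}^4)$ for $i<h$.
Now apply \Cref{thm:correct,thm:time}. \qed
\end{proof}

\section{Related Work}
\label{sec:rw}

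\paragraph{Successor forests.}
Tarjan's implementation of Edmonds' algorithm already keeps a forest of chosen
edges and detects cycles with union-find~\cite{Tarjan77}.
Our procedure \op{Close} is that loop, restricted to closed vertices.
From Stanford and Veanes~\cite{SV23} we take the terms open and closed. They use such a forest as a
summary of a partly known graph, rooted where information is still missing.
Their roots can die, which calls for dynamic trees. Our forest is fixed once its
region is closed, and what changes is the grouping of its roots.

\paragraph{Arborescences and shortest paths.}
The closest work on arborescences is that of Lov\'asz~\cite{Lovasz85} and of
Fischer and Oshman~\cite{FO19}, in the parallel and distributed settings.
They show that one shortest-path computation can replace many contractions.
\Cref{lem:eliminate} is in the same spirit. Their algorithms compute shortest
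paths afresh in each round, whereas our searches are kept and merged.
B\"other, Ki{\ss}ig, and Weyand~\cite{BKW23} describe and compare the sequential
implementations of Edmonds' algorithm.

\paragraph{Shortest paths without sorting.}
A priority queue for each region, together with a bounded amount of work per
visit, is the method of Henzinger et al.~\cite{HKRS97}.
They run one search with fixed edge costs and correct premature labels.
We need many searches whose offsets shift and whose sources merge, and we
discard premature work instead of correcting it.
On general sparse directed graphs, Duan et al.\ broke the sorting bound for
shortest paths~\cite{DMMSY25}. The bound has since been
improved~\cite{DMSY26,GZ26}, but these algorithms take superlinear time.

\section{Conclusion}
\label{sec:conclusion}

Minimum arborescences in planar graphs, and in every proper minor-closed class,
can be found in deterministic linear time, which is optimal.
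The proof rests on a successor forest in each region, which reduces the region
to distances on its boundary and keeps the searches for these distances apart.
The result is asymptotic: our constants are far too large for practical use, and
we have not implemented the algorithm.
The analysis also depends on small separators, and we leave open whether linear
time is possible on general graphs.

\end{document}
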